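# The high-friction limit of the Vlasov–Navier–Stokes system for weak solutions of arbitrary size

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that finite-energy weak solutions of the Vlasov–Navier–Stokes system on the two- or three-dimensional torus converge, along subsequences, to global Leray–Lions solutions of the inhomogeneous Navier–Stokes equations as the Stokes time τ tends to zero. The data may be large and ill-prepared, and no regularity of the limit is assumed. We first show that, in any divergence-free field of the energy class, the particle density stays bounded once a mass O(τ) of particles is removed. We then show that the removed particles exert no force in the limit.

## 1. Introduction

On $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, $d\in\{2,3\}$, consider a spray in the *fine particle regime*:

$$
\begin{aligned}
&\partial_tf+v\cdot\nabla_xf+\tau^{-1}\operatorname{div}_v((u-v)f)=0,\\
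&\partial_tu+u\cdot\nabla u-\Delta u+\nabla p=F:=\tau^{-1}\!\int (v-u)f\,dv,\qquad \operatorname{div}u=0 .
\end{aligned}\tag{1}
$$

As $\tau\to0$ one expects $f\to\rho\otimes\delta_{v=u}$, where

$$
\begin{aligned}
&\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad\operatorname{div}u=0,\\
&\partial_t((1+\rho)u)+\operatorname{div}((1+\rho)u\otimes u)-\Delta u+\nabla p=0 .
\end{aligned}\tag{2}
$$

The difficulty is that the conservation laws bound the particle density only in $L^1$, uniformly in $\tau$. They do not even control the product $\rho u$.

### Previous results

When Brownian diffusion is added to (1), Goudon, Jabin and Vasseur [9] derived (2) by relative entropy, assuming that the limit is smooth. Fang, Li, Qi and Wen [7] recently obtained rates for smooth, well-prepared solutions of that model.

For (1) itself, the best result we know is due to Han-Kwan and Michel [10]. They derive (2) on $\mathbb T^3$ under three assumptions:

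- $u_0$ has Besov regularity above $H^1$;
- $\|f_0\|_{L^1_vL^\infty_x}$ is small;
- the data are well prepared: $\iint|v-u_0|^pf_0\lesssim\tau^{p-1}$ for some $p>3$.

The convergence holds for a short time unless the velocities are also small. They also treat light particles, again for short times or small data. Their method rests on a uniform Lipschitz bound for $u$. Related limits are studied in [5, 12, 18].

Li, Shou and Zhang [13] proved global large-friction limits for the monokinetic reduction with a compressible carrier fluid, for small critical data. They point out how few global derivations start from the kinetic model. We give such a derivation for the incompressible model, without smallness.

### Results

Let $u_0\in L^2$ be divergence-free, and let $f_0\ge0$ satisfy

$$
f_0\in L^\infty,\qquad \iint|\xi|^2f_0\,dx\,d\xi<\infty,\qquad \int \operatorname*{ess\,sup}_x f_0(x,\xi)\,d\xi<\infty .
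$$

Fix $w\in C^1(\mathbb T^d;\mathbb R^d)$ and $\varepsilon=\varepsilon_\tau\in[e^{-1/\tau},1]$ with $\varepsilon_\tau\to\varepsilon_0$. The initial data are

$$
u^\tau(0)=u_0,\qquad f^\tau(0,x,v)=\varepsilon^{-d}f_0\big(x,(v-w(x))/\varepsilon\big).\tag{3}
$$

The main case is $w=0$, $\varepsilon=1$, that is, fixed data. The case $\varepsilon_0=0$ gives asymptotically monokinetic data, well prepared or not.

A field is in the *energy class* if it is divergence-free, $u\in L^\infty(\mathbb R_+;L^2)$ and $\nabla u\in L^2(\mathbb R_+\times\mathbb T^d)$. A *weak solution* is a distributional solution of (1), (3) with $u$ in the energy class and $0\le f\in L^\infty_{\rm loc}([0,\infty);L^1\cap L^\infty)$, such that for a.e. $t$

$$
\mathcal E(t)+\int_0^t\!\!\int|\nabla u|^2+\frac1\tau\int_0^t\!\!\iint|v-u|^2f\le \mathcal E(0),\qquad \mathcal E=\frac12\int|u|^2+\frac12\iint|v|^2f.\tag{4}
$$

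Such solutions exist globally [1].

Let $\Pi$ be the Leray projector. Put $\rho^\tau=\int f^\tau dv$, $\rho_0=\int f_0\,d\xi$ and $j_0=\int(w+\varepsilon_0\xi)f_0\,d\xi$. Let $u_*\in L^2$ be the unique divergence-free field with

$$\Pi((1+\rho_0)u_*)=\Pi(u_0+j_0).$$

**Theorem 1.** *Let $(f^\tau,u^\tau)$ be any weak solutions of (1), (3). Every sequence $\tau\to0$ has a subsequence along which, for all $T<\infty$,*

$$
u^\tau\to u\ \text{ in }L^2((0,T)\times\mathbb T^d),\qquad \rho^\tau\to\rho\ \text{ in }C([0,T];L^1),
$$

*and $\int_0^TW_1(f^\tau,\rho\otimes\delta_{v=u})\,dt\to0$, where $W_1$ is the Wasserstein distance.*

*The limit is a global Leray–Lions solution of (2) with data $(\rho_0,u_*)$. That is, $\rho$ is bounded, $u$ is in the energy class, (2) holds in distributions with these data, and for a.e. $t$*

$$
\frac12\int(1+\rho(t))|u(t)|^2+\int_0^t\!\!\int|\nabla u|^2\le\frac12\int(1+\rho_0)|u_*|^2 .\tag{5}
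$$

This is an analogue for sprays of the theorem of Golse and Saint-Raymond [8] for the Boltzmann equation. The right side of (5) accounts exactly for the energy lost in the initial layer. The whole family therefore converges whenever the Leray–Lions solution is unique; see [11] for such a uniqueness theorem in the plane.

For light particles, multiply $F$ in (1), and both particle terms in (4), by a number $\lambda_\tau>0$.

**Theorem 2.** *If $\lambda_\tau\to0$, then $u^\tau$ and $\rho^\tau$ converge along subsequences as in Theorem 1. The limit $u$ is a Leray solution of the Navier–Stokes equations with datum $u_0$, and $\rho$ is the DiPerna–Lions solution of the transport equation with datum $\rho_0$.*

We do not obtain rates of convergence, and we do not treat a compressible carrier fluid.

### Method

Section 2 shows that a particle cannot join a cluster until $\tau\int(\mathcal M|\nabla u|)^2dt$ becomes of order one along its path, where $\mathcal M$ is the maximal function. Only a mass $O(\tau)$ ever reaches this threshold. The argument combines the Riccati equation known from the physics of inertial particles [6, 15] with maximal functions along trajectories, as in Crippa and De Lellis [2].

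This bound is critical: a mass $\tau$ moving at speed $\tau^{-1/2}$ could produce a stress of order one. Section 4 uses the fluid equation to show that no force results. Its basic principle is related to [3]: a force of nearly constant direction on a thin set cannot be balanced by pressure. We also use random dyadic grids [16] and a count of fast encounters in the spirit of [17].

## 2. Most particles never cluster

In this section $u$ is any field in the energy class. Label particles by $z=(x,\xi)$ and let

$$
X'=V,\qquad \tau V'=u(t,X)-V,\qquad X(0)=x,\quad V(0)=w(x)+\varepsilon\xi .
$$

The phase-space field is in $L^1_{\rm loc}(W^{1,1}_{\rm loc})$ and has divergence $-d/\tau$. Divided by $1+|v|$, it lies in $L^1_{\rm loc}(\mathbb R_+;L^1+L^\infty)$, since $u\in L^d_{\rm loc}$. By DiPerna and Lions [4], the flow is defined almost everywhere and multiplies volumes by $e^{-dt/\tau}$. Moreover, every solution of the Vlasov equation in $L^\infty_{\rm loc}(L^1\cap L^\infty)$ is the image of its datum under the flow.

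For a weight $a(z)$, let $\rho[a]$, $j[a]$, $K[a]$ be the images under $X(t)$ of $a\,dz$, $Va\,dz$, $V\otimes V\,a\,dz$. They satisfy

$$
\partial_t\rho+\operatorname{div}j=0,\qquad \tau(\partial_tj+\operatorname{div}K)=\rho u-j.\tag{6}
$$

The velocity $V(t)$ is a convex combination of $V(0)$ and the values $u(s,X(s))$. Hence, for $a\ge0$,

$$
\int|V(t)|^2a\,dz\le\int|V(0)|^2a\,dz+\|\rho[a]\|_{L^\infty_{t,x}}\|u\|^2_{L^\infty L^2}.\tag{7}
$$

**Lemma 3.** *Let $0<\delta\le1/16$. Let the matrix $J$ solve $\tau J''+J'=BJ$ on $[0,t]$ with $J(0)=\mathrm{Id}$. Assume $\tau|J'(0)|\le\delta$ and $\tau\int_0^t|B|^2\le4\delta^2$, in operator norm. Then $J(t)$ is invertible. If $\operatorname{tr}B=0$, then $\det J(t)\ge e^{-27\delta}$.*

*Proof.* Work on the maximal interval where $J$ is invertible and $A=J'J^{-1}$ satisfies $\tau|A|<1/2$. There $\tau A'+A=B-\tau A^2$, so

$$A(s)=e^{-s/\tau}A(0)+\int_0^s\tau^{-1}e^{-(s-s')/\tau}(B-\tau A^2)(s')\,ds'.$$

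Young's convolution inequality and $|\tau A^2|\le|A|/2$ give $\tau\|A\|_\infty\le5\delta<1/2$ and $\sqrt\tau\|A\|_2\le6\delta$. Since $(\log\det J)'=\operatorname{tr}A$, the interval is all of $[0,t]$. If $\operatorname{tr}B=0$, then

$$|\log\det J(t)|=\tau\Big|\operatorname{tr}\Big(A(t)-A(0)+\int_0^tA^2\Big)\Big|\le3(6\delta+36\delta^2)\le27\delta.\qquad\square$$

**Proposition 4.** *Let $0<\delta\le1/16$, $\tau\|\nabla w\|_\infty\le\delta$ and $0\le b=b(\xi)\in L^1\cap L^\infty$. There is a set $\mathcal G$ of labels such that*

$$
\rho[1_{\mathcal G}b](t)\le e^{30\delta}\|b\|_1\quad\text{for all }t\ge0,\qquad \int_{\mathcal G^c}b\,dz\le C_d\,\delta^{-3}\tau\,\|b\|_1\|\nabla u\|^2_{L^2_{t,x}} .
$$

*Proof.* Suppose first that $u\in L^\infty_tC^2_x$, and lift everything periodically to $\mathbb R^d$. For a suitable constant, $\Gamma=C_d\mathcal M|\nabla u|$ satisfies the standard estimates

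$$
|\nabla u|\le\Gamma,\quad |u(x)-u(x')|\le|x-x'|(\Gamma(x)+\Gamma(x')),\quad \|\Gamma\|_{L^2(\mathbb T^d)}\le C\|\nabla u\|_{L^2(\mathbb T^d)} .
$$

Call $z$ *alive* at time $t$ if $\tau\int_0^t\Gamma(s,X(s,z))^2ds\le\delta^2$.

Fix $t$ and $\xi$. At alive labels, Lemma 3 with $B=\nabla u(s,X)$ gives $\det\partial_xX(t)\ge e^{-27\delta}$.

Let $(x,\xi)\ne(x',\xi)$ both be alive, with trajectories $X,\tilde X$, and put $Z=X-\tilde X$. Then $\tau Z''+Z'=BZ$, where

$$B=(u(X)-u(\tilde X))\otimes Z/|Z|^2$$

and $B=0$ where $Z=0$. We have $\tau\int_0^t|B|^2\le4\delta^2$, and $Z'(0)=A_0Z(0)$ for a matrix with $\tau|A_0|\le\delta$. Lemma 3 gives $Z(t)\ne0$.

Thus $X(t,\cdot,\xi)$ is injective on the alive set. By periodicity it is also injective modulo $\mathbb Z^d$. Apply the area formula and integrate against $b(\xi)d\xi$. This shows that the particles alive at time $t$ have spatial density at most $e^{27\delta}\|b\|_1$.

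Let $\mathcal G$ consist of the labels that stay alive forever. Every other label accumulates exactly $\delta^2$ while alive, so

$$
\delta^2\int_{\mathcal G^c}b\,dz\le\tau\int_0^\infty\!\!\int_{\text{alive at }t}\Gamma(t,X)^2\,b\,dz\,dt\le C\tau\|b\|_1\|\nabla u\|_{L^2_{t,x}}^2 .
$$

For general $u$, apply this to spatial mollifications $u_l\to u$, obtaining sets $\mathcal G_l$. Along a subsequence, $1_{\mathcal G_l}\rightharpoonup\chi$ weakly-$*$. The Vlasov solutions with field $u_l$ and weight $1_{\mathcal G_l}b$ converge weakly-$*$ to a solution with field $u$. By uniqueness, it is the one with weight $\chi b$. Hence

$$\rho[\chi b]\le e^{27\delta}\|b\|_1,\qquad \int(1-\chi)b\,dz\le C\delta^{-2}\tau\|b\|_1\|\nabla u\|_{L^2_{t,x}}^2.$$

The first bound holds for every $t$, by continuity of trajectories. Take $\mathcal G=\{\chi\ge1-\delta\}$. $\square$

**Proposition 5.** *Let $u^\tau$ be bounded in the energy class and converge weakly to $u$ as $\tau\to0$. For every $a\in L^1(dz)$, the density $\rho^\tau[a]$ converges in $C([0,T];L^1)$ to the DiPerna–Lions solution of $\partial_t\rho+\operatorname{div}(\rho u)=0$ with datum $\int a\,d\xi$.*

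*Proof.* Both solution maps are linear $L^1$ contractions. So it suffices to take $a=1_A(x)b(\xi)$, with $b\ge0$ bounded, compactly supported and of integral one. By [4], the transport equation with datum $1_A$ has a unique bounded solution. It is an indicator function $1_{A_t}$ and is continuous in $L^1$.

Fix $\delta$, take $\mathcal G$ from Proposition 4, and let $\tilde\rho^\tau=\rho^\tau[1_{\mathcal G}a]\le e^{30\delta}$. By (7), the corresponding $j$ and $K$ are bounded in $L^\infty L^1$. By (6), $\tilde\rho^\tau$ is relatively compact in $C([0,T];H^{-1})$, and $j-\tilde\rho^\tau u^\tau\to0$ in distributions.

Since $u^\tau\rightharpoonup u$ in $L^2H^1$, every limit of $\tilde\rho^\tau$ solves the transport equation with datum $1_A$. So $\tilde\rho^\tau(t)\rightharpoonup1_{A_t}$ in $L^2$, uniformly in $t$. Finally,

$$
\|\tilde\rho^\tau(t)-1_{A_t}\|_1\le\int(\tilde\rho^\tau(t)-1_{A_t})(1-2\cdot1_{A_t})\,dx+2(e^{30\delta}-1).
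$$

The integral tends to zero uniformly, because $\{1_{A_t}\}_{t\le T}$ is compact in $L^2$. The discarded mass is $O(\tau\delta^{-3})$. Let $\tau\to0$ and then $\delta\to0$. $\square$

## 3. Proof of the theorems

Apply Proposition 4 to $u^\tau$ with $\delta=1/16$ and $b=\operatorname{ess\,sup}_xf_0$. Put $\mathcal B=\mathcal G^c$. A subscript $\mathcal G$ or $\mathcal B$ denotes the contribution of these labels, with weight $f_0$. Define the slip velocity

$$g(t,z)=V-u^\tau(t,X).$$

In the setting of Theorem 1, inequality (4) and Proposition 4 give

$$
\rho_{\mathcal G}\le C,\qquad\int_{\mathcal B}f_0\le C\tau,\qquad\int_0^\infty\!\!\int|g|^2f_0\le C\tau,\qquad\sup_t\int|V|^2f_0\le C.\tag{8}
$$

These estimates show that $F_{\mathcal B}$ is bounded in $L^2_tL^1_x$, but not that it is small. The following statement is proved in Section 4.

**Proposition 6.** *For every smooth field $\varphi$ on $[0,T]\times\mathbb T^d$, we have $\int_0^T\!\int F_{\mathcal B}\cdot\varphi\to0$.*

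### Proof of Theorem 1

**Compactness.** Extract a weak limit $u$ of $u^\tau$. By Proposition 5, $\rho^\tau\to\rho$ in $C([0,T];L^1)$, where $\rho$ is bounded and solves the transport equation. By (8), $\rho_{\mathcal G}\to\rho$ in $C([0,T];L^p)$ for all $p<\infty$, and

$$
j_{\mathcal G}-\rho_{\mathcal G}u^\tau\to0\text{ in }L^2_{t,x},\quad K_{\mathcal G}-\rho_{\mathcal G}u^\tau\otimes u^\tau\to0\text{ in }L^1_{t,x},\quad j_{\mathcal B}\to0\text{ in }L^\infty L^1.\tag{9}
$$

Adding (6) to the fluid equation shows that each Fourier coefficient of $\Pi(u^\tau+j^\tau[f_0])$ is uniformly Lipschitz in time. So $\Pi((1+\rho_{\mathcal G})u^\tau)$, which is bounded in $L^2_{t,x}$, is relatively compact in $L^2H^{-1}$. As in [14], it follows that

$$
\iint(1+\rho_{\mathcal G})|u^\tau-u|^2=\iint\Pi((1+\rho_{\mathcal G})u^\tau)\cdot(u^\tau-u)-\iint(1+\rho_{\mathcal G})u\cdot(u^\tau-u)\to0 .
$$

By duality, $W_1(f^\tau,\rho\otimes\delta_u)$ is at most a constant times

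$$\int_{\mathcal B}(1+|V|)f_0+\int|g|f_0+\int|u^\tau-u|+\int|\rho_{\mathcal G}-\rho|(1+|u|).$$

This tends to zero in $L^1(0,T)$.

**The momentum equation.** We have

$$
\partial_t(u^\tau+j_{\mathcal G})+\operatorname{div}(u^\tau\otimes u^\tau+K_{\mathcal G})-\Delta u^\tau+\nabla p=F_{\mathcal B}.
$$

By (9) and Proposition 6, this converges to the momentum equation in (2) with initial momentum $u_0+j_0$. Against divergence-free test fields, that momentum equals $(1+\rho_0)u_*$.

**The initial layer.** For $0\le s\le S$ define

$$U^\tau(s)=u^\tau(\tau s),\qquad W^\tau(s)=1_{\mathcal G}V(\tau s),\qquad R^\tau(s)=1_{\mathcal G}u^\tau(\tau s,X(\tau s)).$$

The first is bounded in $L^\infty_sL^2(dx)$, and the others in $L^\infty_sL^2(f_0dz)$. Let $U,W,R$ be weak-$*$ limits.

For bounded $a$, Proposition 5 and (8) give $\rho^\tau[1_{\mathcal G}af_0](\tau s)\to\int af_0\,d\xi$ strongly in $L^2$, uniformly in $s\le S$. Hence $R(s,x,\xi)=U(s,x)$. Passing to the limit in $\partial_sW^\tau=R^\tau-W^\tau$ gives $\partial_sW=U-W$.

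For smooth divergence-free $\varphi(x)$, the fluid equation and (8) give

$$
\frac d{ds}\int U^\tau\cdot\varphi=\int(W^\tau-R^\tau)\cdot\varphi(X(\tau s))f_0\,dz+O(\sqrt\tau)\quad\text{in }L^2(0,S).
$$

Also $\varphi(X(\tau s))\to\varphi(x)$ in $L^2(f_0dz)$. So $\partial_sU=\Pi\int(W-U)f_0\,d\xi$.

Let $L^2_\sigma$ be the space of divergence-free $L^2$ fields. On the Hilbert space $L^2_\sigma\times L^2(f_0dz)$, the pair $Y=(U,W)$ therefore solves

$$Y'=-\mathcal L^*\mathcal LY,\qquad Y(0)=(u_0,w+\varepsilon_0\xi),$$

where $\mathcal L(U,W)=W-U\in L^2(f_0dz)$ is a bounded operator. By the spectral theorem, $Y(S)$ converges as $S\to\infty$ to the orthogonal projection of $Y(0)$ onto $\ker\mathcal L$. This projection is $(u_*,u_*)$.

By lower semicontinuity, the drag dissipation on $[0,\tau S]$ has lower limit at least

$$\int_0^S\|\mathcal LY\|^2ds=\tfrac12\|Y(0)\|^2-\tfrac12\|Y(S)\|^2.$$

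Moreover $\mathcal E^\tau(0)\to\frac12\|Y(0)\|^2$. Passing to the limit in (4), using (9), bounds the left side of (5) by $\frac12\|Y(S)\|^2$. Let $S\to\infty$. $\square$

### Proof of Theorem 2

The first two bounds in (8) still hold, and now $\iint|g|^2f_0\le C\tau/\lambda_\tau$. Hence $\|\lambda_\tau F_{\mathcal B}\|_{L^2L^1}\le C\sqrt{\lambda_\tau}$.

By (6), $\lambda_\tau F_{\mathcal G}=-\lambda_\tau(\partial_tj_{\mathcal G}+\operatorname{div}K_{\mathcal G})$. By (7), $j_{\mathcal G}$ and $K_{\mathcal G}$ are bounded in $L^\infty L^1$. So the force tends to zero in distributions, and the Fourier coefficients of $u^\tau$ converge uniformly on $[0,T]$ along a subsequence.

Together with the $L^2H^1$ bound, this gives strong convergence in $L^2_{t,x}$. The equation and the energy inequality pass to the limit, and Proposition 5 applies to $\rho^\tau$. $\square$

## 4. The exceptional particles exert no force

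We prove Proposition 6. Write $u=u^\tau$ and assume $T\in\mathbb N$. All statements are for sufficiently small $\tau$.

On $[0,T]$ we have $\|f^\tau\|_\infty\le e^{C/\tau}$. The usual interpolation with the kinetic energy gives

$$\|\rho^\tau(t)\|_{L^{5/3}}\le e^{C/\tau}.\tag{10}$$

We use only (8), (10), the energy bounds on $u$, and the equations for $u$, $X$, $V$. We may therefore assume $d=3$. If $d=2$, add a uniformly distributed coordinate $x_3\in\mathbb T$ to the label and set $X_3=x_3$, $V_3=u_3=0$.

### 4.1. Reduction to fast particles

By (8), the measure $\tau^{-1}f_0\,dz$ has bounded mass on $\mathcal B$. The function $\int_0^T(|g|^2+\tau|V|^2)\,dt$ has bounded integral against it. Let $\mathcal B'\subset\mathcal B$ be the set where this function is at most $\tau^{-1/10}$. Chebyshev's inequality and Cauchy–Schwarz give

$$\|F_{\mathcal B\setminus\mathcal B'}\|_{L^1_{t,x}}\le C\tau^{1/20}.$$

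Define

$$m=\tau^{-1}1_{\mathcal B'}f_0\,dz,\qquad P=dt\otimes m\ \text{ on }\Omega=(0,T)\times\mathcal B',\qquad \mu_t=X(t)_\#m .$$

Points of $\Omega$ are written $\omega=(t,z)$, and $X,V,g$ are functions on $\Omega$. We have

$$\int(1+|g|^2+\tau|V|^2)\,dP\le C,\qquad \iint F_{\mathcal B'}\cdot\varphi=\int g\cdot\varphi(t,X)\,dP.$$

Since $\tau V'=-g$, every label in $\mathcal B'$ satisfies $\sup_t|V|^2\le\int_0^T(|V|^2+2\tau^{-1}|V||g|)\,dt$. Consequently

$$
|V|\le2\tau^{-4/5},\qquad\sqrt\tau\,|V(t)-V(s)|\le\tau^{-11/20}|t-s|^{1/2}.\tag{11}
$$

The fluid equation reads

$$\partial_tu-\Delta u+\nabla p=F_{\mathcal B'}+G,\qquad G=-u\cdot\nabla u+F_{\mathcal G}+F_{\mathcal B\setminus\mathcal B'}.$$

Here $\|u\cdot\nabla u\|_{L^{5/4}_{t,x}}\le C$ and $\|F_{\mathcal G}\|_{L^2_{t,x}}\le C\tau^{-1/2}$. For measurable $E\subset(0,T)\times\mathbb T^3$, therefore,

$$\iint_E|G|\le C\big(|E|^{1/5}+\tau^{-1/2}|E|^{1/2}+\tau^{1/20}\big).\tag{12}$$

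**Proposition 7.** *Let $H(t,x,\eta)\in\mathbb R^3$ be bounded and Lipschitz, with $H(t,x,0)=0$. Put $h=H(t,X,\sqrt\tau V)$. Then $\int g\cdot h\,dP\to0$.*

This implies Proposition 6. Take $\phi\in C_c^\infty(\mathbb R^3;\mathbb R^3)$ equal to the identity near $0$. Fix $\alpha>0$ and put $\kappa=\alpha\tau^{-1/2}$. Integrating $\frac d{dt}[\kappa\phi(V/\kappa)\cdot\varphi(t,X)]$ against $\tau\,dP$ gives

$$\Big|\int g\cdot D\phi(V/\kappa)^{\mathsf T}\varphi\,dP\Big|\le C\tau(\kappa+\kappa^2)=C(\alpha\sqrt\tau+\alpha^2).$$

The remainder is covered by Proposition 7 with $H=(\mathrm{Id}-D\phi(\eta/\alpha))^{\mathsf T}\varphi$. Let $\tau\to0$ and then $\alpha\to0$.

The rest of the paper proves Proposition 7.

### 4.2. Scales and cells

Let $r_k=2^{-k}$. Choose $k_*$ so that $r_*=r_{k_*}\in(\frac12\tau^{9/10},\tau^{9/10}]$. By (11), for each fixed $\ell\ge0$ and all $k\ge k_*$,

$$|t-s|\le4^\ell r_k^2\quad\Longrightarrow\quad|X(t,z)-X(s,z)|\le r_k/10.\tag{13}$$

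Define the density of exceptional particles at scale $k\in\mathbb Z$ by

$$\theta_k(\omega)=\frac{\mu_t(B(X,r_k))}{\gamma(r_k)},\qquad\gamma(r)=r+(r/r_*)^{3/2}.$$

We use the following properties:

- $\gamma(sr)\le s^{3/2}\gamma(r)$ for $s\ge1$, so $\theta_{k+1}\le3\theta_k$;
- $\theta_k\le C_0$ for $k\le k_*$, with a fixed $C_0\ge1$;
- $\gamma(r_k)\le2r_k$ for $k\ge3k_*$.

Translate the dyadic grid of $\mathbb T^3$ by $y\in\mathbb T^3$. We will average over $y$ at the end, and all constants are independent of it.

A *cell* of generation $k\ge0$ is a set $Q=I\times q$, where $I$ is a dyadic time interval of length $r_k^2$ and $q$ is a grid cube of side $r_k$. Let $Q_k(\omega)$ be the cell containing $(t,X)$, and $q_k(\omega)$ its cube. Write $P(Q)=P\{(t,X)\in Q\}$.

Let $\mathbb E_k$ be conditional expectation with respect to the cells of generation $k$, and put $g_k=\mathbb E_kg$. By orthogonality,

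$$\sum_k\|g_{k+1}-g_k\|^2_{L^2(P)}\le C.\tag{14}$$

Sobolev's inequality on each cube of generation $k$ gives, for $p=1,2$,

$$\sum_q\sup_q|W|^p\le Cr_k^{-3}\sum_{i=0}^4r_k^{ip}\|\nabla^iW\|_{L^p}^p.\tag{15}$$

If $W$ has frequencies $O(2^k)$, the right side is at most $Cr_k^{-3}\|W\|_{L^p}^p$.

We write $S_k=\sum_{j=0}^k\Delta_j$ for the inhomogeneous Littlewood–Paley cutoffs.

### 4.3. The mean slip is small at most dense scales

Let $k\ge k_*$.

- The scale $k$ is *$(c,D)$-dense* at $\omega$ if $\theta_k\ge c$ and $\theta_j\le D\theta_k$ for all $j\le k$. This does not depend on $y$.
- It is *$(R,\ell)$-interior* at $\omega$ if $B(X,3Rr_k)\subset q_{k-\ell}(\omega)$. For fixed $\omega$ and $k$, this fails for a set of $y$ of measure at most $18R2^{-\ell}$.

**Lemma 8.** *For each $D\ge1$ there is $R=R(D)\ge3$ with the following property. Given $c>0$ and $\ell\in\mathbb N$, there are functions $a_k,\beta\ge0$ on $\Omega$ such that*

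$$\int\sum_ka_k^2\,dP\le C,\qquad P\{\beta>\eta\}\le C\tau^{1/20}/\eta\quad(\eta>0),$$

*and $|g_{k-\ell}|\le a_k+\beta$ wherever $k$ is $(c,D)$-dense and $(R,\ell)$-interior. The constant $C$ may depend on $c,D,\ell$.*

*Proof.* Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\alpha(s)=\chi(s/R)/(1+s^2)$. Define a matrix field $\Psi$ by

$$\Psi(x)e=\tfrac12\operatorname{curl}\big(\alpha(|x|)\,e\times x\big).$$

It is symmetric, even and compactly supported. It has integral zero, and each $\Psi e$ is divergence-free. For $|e|=1$,

$$e\cdot\Psi(x)e\ge\alpha(|x|)+\tfrac12|x|\alpha'(|x|)\ge\tfrac1{100}1_{|x|\le3}-C'R^{-2}1_{|x|\le2R},\tag{16}$$

where $C'$ is absolute. Here we used $(1+s^2)^{-1}-s^2(1+s^2)^{-2}=(1+s^2)^{-2}$.

Fix $\omega$ and a dense interior scale $k$. Write

$$r=r_k,\qquad \bar\mu=\mu_t(B(X,r)),\qquad \bar g=g_{k-\ell}(\omega),\qquad Q^*=Q_{k-\ell}(\omega).$$

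Let $Q=Q_k(\omega)=I\times q$, with $I=[t_I,t_I+r^2)$ and $q$ centred at $x_q$. Density and (13) give

$$\bar\mu\ge cr,\qquad\mu_t(B(X,sr))\le3Ds^{3/2}\bar\mu\quad(s\ge1),\qquad P(Q)\le P(Q^*)\le Cr^2\bar\mu.\tag{17}$$

Assume $\bar g\ne0$ and put $e=\bar g/|\bar g|$. Fix $0\le\zeta\in C_c^\infty(0,1)$ of integral one, and set

$$\psi(s,x)=\zeta\big((s-t_I)/r^2\big)\,\Psi\big((x-x_q)/r\big)e.$$

This field is supported in $Q^*$. By (13), (16) and (17),

$$\int e\cdot\psi\,dP\ge r^2\bar\mu\Big(\frac1{100}-3C'DR^{-2}(3R)^{3/2}\Big)\ge\frac{r^2\bar\mu}{200},$$

provided $R=R(D)$ is large. Testing the fluid equation with $\psi$ yields

$$
\frac{r^2\bar\mu}{200}|\bar g|\le\Big|\int(g-\bar g)\cdot\psi\,dP\Big|+\Big|\iint u\cdot(\partial_s\psi+\Delta\psi)\Big|+\iint|G||\psi|.\tag{18}
$$

We divide by $r^2\bar\mu$ and estimate the three terms.

*First term.* The oscillation of $\psi$ on a cell of generation $j$ is at most $C2^{k-j}$. Expand $g-\bar g$ in martingale differences and use (17). The contribution is at most $Cb_{k-\ell}(\omega)$, where

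$$b_i=\sum_{j\ge i}2^{i-j}\,\mathbb E_i|g_{j+1}-g_j|.$$

By (14) and Young's inequality, $\sum_i\|b_i\|^2_{L^2(P)}\le C$.

*Second term.* Let $W_k$ be the pair of convolutions of $u$ with $r^{-3}\Psi(\cdot/r)$ and $r^{-3}(\Delta\Psi)(\cdot/r)$. The second term of (18) is at most $CA_Q$, where

$$A_Q^2=r^4\int_I|W_k(s,x_q)|^2ds.$$

The Fourier transform of $\Psi$ is a Schwartz function vanishing to second order at $0$. So (15) and Plancherel's theorem give

$$\sum_k\ \sum_{Q\text{ of generation }k}r_k^{-3}A_Q^2\le C\|\nabla u\|^2_{L^2_{t,x}}.$$

By (17), $A_Q/(r^2\bar\mu)\le Cb'_k(\omega)$, where $b_k'=A_{Q_k}(r_k^3P(Q_k))^{-1/2}$. The last display shows that $\sum_k\|b'_k\|^2_{L^2(P)}\le C$. Set $a_k=C(b_{k-\ell}+b'_k)$.

*Third term.* By (13), $\psi$ is supported in

$$E=\{(s,x):\ \mu_s(B(x,5Rr_j))\ge cr_j\text{ for some }j\ge k_*\}.$$

Fubini's theorem and Chebyshev's inequality give $|E|\le C\sum_{j\ge k_*}r_j^2\le C\tau^{9/5}$. Hence $\iint_E|G|\le C\tau^{1/20}$ by (12). The third contribution is at most

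$$\beta=C\sup_j\frac1{P(Q_j)}\iint_{Q_j\cap E}|G|.$$

Selecting maximal cells gives the stated bound on $P\{\beta>\eta\}$. $\square$

### 4.4. Fast encounters are rare

Fix $\delta\in(0,1)$ and put $\kappa=\delta\tau^{-1/2}$. Define

$$N(t,z)=\sup_{k\ge k_*}\frac1{r_k}\,m\big\{z':\ \operatorname{dist}(X(t,z'),X(t,z))\le2r_k,\ |V(t,z')-V(t,z)|\ge\kappa\big\}.$$

**Lemma 9.** *For all $\lambda>0$, we have $P\{N>\lambda\}\le C\delta^{-2}\lambda^{-1}$.*

*Proof.* For two labels $z,z'$, let $Y$ be the difference of their lifted trajectories. Split $[0,T]$ into intervals on each of which $\int(2|Y''|/\kappa+4|Y'|)\le1$. This requires at most

$$\nu(z,z')=1+\int_0^T(2|Y''|/\kappa+4|Y'|)\,dt$$

intervals. Since $\tau V'=-g$, we have $\iint\nu\,dm\,dm\le C\delta^{-1}\tau^{-1/2}$.

Suppose $t_1,t_2$ lie in one such interval, with $|Y'(t_1)|\ge\kappa$ and $\operatorname{dist}(Y(t_i),\mathbb Z^3)\le2s_i\le2r_*$. Then $Y(t_1)$ and $Y(t_2)$ are close to the same lattice point, and $|Y(t_1)-Y(t_2)|\ge\frac\kappa2|t_1-t_2|$. Hence

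$$|t_1-t_2|\le4(s_1+s_2)/\kappa.\tag{19}$$

Fix $z$. For each $t$ with $N(t,z)>\lambda$, choose a radius $s$ witnessing this, and consider the interval $[t-4s/\kappa,t+4s/\kappa]$. Vitali's lemma gives a disjoint subfamily, with radii $s_l$, such that

$$|\{t:N(t,z)>\lambda\}|\le40\kappa^{-1}\sum_ls_l.$$

By (19), each $z'$ is counted for at most $\nu(z,z')$ members of the subfamily. So $\lambda\sum_ls_l\le\int\nu(z,z')\,dm(z')$. Integrate in $z$. $\square$

### 4.5. A stopping scale

Let $\Lambda,\Theta\ge C_0$. For a cell $Q$ of generation $k\ge k_*$ with centre $(t_Q,x_Q)$, put

$$\hat\theta(Q)=\mu_{t_Q}(B(x_Q,2r_k))/\gamma(r_k).$$

By (13), $\theta_k\le\hat\theta(Q_k)\le8\theta_{k-2}$. Define the stopping times

$$
\begin{aligned}
\sigma_1&=\inf\{k\ge k_*:\ P(Q_k)\ge\Lambda r_k^3\text{ and }|g_k|\le\delta\},\\
\sigma_2&=\inf\{k\ge k_*:\ \hat\theta(Q_k)>\Theta\},
\end{aligned}
$$

and $\sigma=\min(\sigma_1,\sigma_2)$. Then

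$$\theta_j\le\Theta\quad\text{for all }j\le k,\text{ on }\{\sigma>k\}.\tag{20}$$

**Lemma 10.** *Given $\delta$ and $\Lambda$, one can choose $\Theta$ so that $\limsup_{\tau\to0}\int P\{\sigma_2<\sigma_1\}\,dy\le\delta^2$.*

*Proof.* Use Lemma 8 with $c=D=1$. Choose $\ell$ so that $36R2^{-\ell}\sup_\tau P(\Omega)\le\delta^2/2$.

For $i=1,\dots,J$, put $L_i=3^{\ell+i}\Lambda$ and let $s_i(\omega)$ be the first $k$ with $\theta_k>L_i$. These scales do not depend on $y$. When finite, they are distinct, exceed $k_*+\ell$, and are $(1,1)$-dense. Set $\Theta=8L_J$.

Suppose $\sigma_2<\sigma_1$. Then $s_J\le\sigma_2-2$. If $s_i$ is interior, (13) gives

$$P(Q_{s_i-\ell})\ge4^\ell L_i\,r_{s_i}^3\ge\Lambda r^3_{s_i-\ell}.$$

Since $s_i-\ell<\sigma_1$, we must have $\delta<|g_{s_i-\ell}|\le a_{s_i}+\beta$. So one of the following holds:

1. more than half of the $s_i$ are not interior;
2. $\beta>\delta/2$;
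3. $\sum_ka_k^2\ge J\delta^2/8$.

These events have $P\otimes dy$-measure at most $\delta^2/2$, $o(1)$ and $C_\ell/(J\delta^2)$ respectively. Take $J$ large. $\square$

Fix this $\Theta$. The next two lemmas concern the scales before $\sigma$.

**Lemma 11.** *Fix $A>0$ and let $n=O(1/\tau)$. Then $\int Z(y)\,dy\to0$, where*

$$Z(y)=\tau\sum_{3k_*<k\le n}\int_{\sigma>k}\min(|g_k|,A)^2\,\theta_k\,dP .$$

*Proof.* Fix $c\in(0,1)$. The scales with $\theta_k<c$ contribute at most $CA^2c$.

By (20), all other scales are $(c,\Theta/c)$-dense. Apply Lemma 8 with $R=R(\Theta/c)$ and some $\ell$. After averaging in $y$, the non-interior scales contribute at most $CA^2\Theta R2^{-\ell}$.

At the remaining scales, $|g_k|\le|g_k-g_{k-\ell}|+a_k+\beta$. By (14) and Lemma 8, their contribution is at most

$$C_{c,\Theta,\ell}\Big(\tau+\int\min(\beta,A)^2dP\Big)\to0.$$

Let $\tau\to0$, then $\ell\to\infty$, then $c\to0$. $\square$

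**Lemma 12.** *For all $k\ge3k_*$, we have $\int_{\sigma>k}\operatorname{osc}_{Q_k}(S_ku)\,dP\le C_\Theta$.*

*Proof.* Write $Q_k(\omega)=I\times q_k$. The oscillation is at most

$$C\sum_{j=0}^k\Big(r_k\sup_{q_j}|\nabla\Delta_ju(t)|+\int_I\sup_{q_j}|\partial_s\Delta_ju(s)|\,ds\Big).$$

Fix $t$ and a cube of generation $j\le k$. By (20), the labels in this cube with $\sigma>k$ have $m$-mass at most $3\Theta\gamma(r_j)$.

Let $W$ have frequencies $O(2^j)$, and let $p\in\{1,2\}$. By (15), both $\sup_{q_j}|W(t)|$ and $|I|^{-1}\int_I\sup_{q_j}|W(s)|\,ds$ have norm in $L^p(\{\sigma>k\},P)$ at most

$$C_\Theta\,d_j^{1/p}\|W\|_{L^p_{t,x}},\qquad d_j=\gamma(r_j)r_j^{-3}\le2\cdot2^{-3(k-j)/2}r_k^{-2}.$$

The fluid equation gives

$$\partial_s\Delta_ju=\Delta_j(\Delta u+\Pi F_{\mathcal G})+\Delta_j\Pi(F_{\mathcal B}-u\cdot\nabla u).$$

The first part is $O(2^j+\tau^{-1/2})$ in $L^2_{t,x}$. The second is $O(1)$ in $L^1_{t,x}$, because the operators $\Delta_j\Pi$ are uniformly bounded on $L^1$. The integral in the statement is therefore at most

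$$C_\Theta\sum_{j\le k}\Big(d_j^{1/2}\big(r_k+r_k^2(2^j+\tau^{-1/2})\big)+d_jr_k^2\Big)\le C_\Theta.\qquad\square$$

### 4.6. Proof of Proposition 7

Fix $M\in\mathbb N$ and $A>0$. Let $C_1$ be a large constant, fixed in Step 2, and put

$$L=\lceil C_1/(M\tau)\rceil,\qquad k_i=k_*+iL\quad(0\le i\le M),\qquad n=k_M.$$

Below, $C$ does not depend on $\delta,\Lambda,\Theta,M,A$. The symbol $o(1)$ refers to $\tau\to0$ with these parameters fixed, uniformly in $y$.

Put $e(y)=\delta+P\{\sigma_2<\sigma_1\}^{1/2}$. By the definition of $\sigma_1$ and Cauchy–Schwarz,

$$\int_{\sigma\le n}|g_\sigma|\,dP\le Ce(y).\tag{21}$$

**Step 1: the set $\{\sigma\le n\}$.** Suppose $\sigma=\sigma_1=k\le n$ at $\omega=(t,z)$, and let $\omega'=(t',z')$ lie in the same cell. By (13), $\operatorname{dist}(X(t,z'),X(t,z))\le2r_k$.

If $|V(t,z')-V(t,z)|<\delta\tau^{-1/2}$, then (11) gives $|h(\omega')-h(\omega)|\le C\delta+o(1)$. The other points $\omega'$ of the cell have measure at most $r_k^3N(\omega)\le P(Q_k)N(\omega)/\Lambda$. Hence

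$$|h-\mathbb E_\sigma h|(\omega)\le C\delta+C\min(1,N/\Lambda)+o(1).$$

By Lemma 9, $\|\min(1,N/\Lambda)\|_{L^2(P)}\le C\delta^{-1}\Lambda^{-1/2}$. Also

$$\int_{\sigma\le n}g\cdot\mathbb E_\sigma h\,dP=\int_{\sigma\le n}g_\sigma\cdot\mathbb E_\sigma h\,dP.$$

Using (21), we obtain

$$\Big|\int_{\sigma\le n}g\cdot h\,dP\Big|\le Ce(y)+C\delta^{-1}\Lambda^{-1/2}+o(1).\tag{22}$$

**Step 2: replacing $V$ by a smoothed fluid velocity.** Put $h_k=H(t,X,\sqrt\tau\,S_ku(t,X))$. By (10) and Sobolev's inequality,

$$\int|u-S_nu|(t,X)\,dP\le\tau^{-1}e^{C/\tau}\int_0^T\|u-S_nu\|_{L^{5/2}}\,dt\le C\tau^{-1}e^{C/\tau}2^{-7n/10}.$$

Choose $C_1$, depending only on the data and $T$, so that this tends to zero. Since $V=u(t,X)+g$ and $H$ is bounded and Lipschitz, $h-h_n\to0$ in $L^2(P)$.

At the coarsest scale, $H(t,x,0)=0$ and Bernstein's inequality give

$$|h_{k_0}|\le C\sqrt\tau\,r_*^{-1/2}\|u(t)\|_{H^1}.$$

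So $h_{k_0}\to0$ in $L^2(P)$.

For $i\ge1$ we have $k_i\ge3k_*$. Lemma 12 and the boundedness of $H$ then give

$$\|h_{k_i}-\mathbb E_{k_i}h_{k_i}\|_{L^2(\{\sigma>k_i\},P)}\to0.\tag{23}$$

This also holds for $i=0$, by the previous estimate.

**Step 3: the set $\{\sigma>n\}$.** We use the telescoping identity

$$h_n1_{\sigma>n}=h_{k_0}1_{\sigma>k_0}+\sum_{i=1}^M(h_{k_i}-h_{k_{i-1}})1_{\sigma>k_i}-\sum_{i=1}^Mh_{k_{i-1}}1_{k_{i-1}<\sigma\le k_i}.$$

Integrate it against $g\,dP$. By (23), up to $o(1)$ we may replace $g$ by $g_{k_i}$ in the first sum and by $g_\sigma$ in the second. The second sum is then bounded by (21).

In the first sum use

$$|g_{k_i}|\le\min(|g_{k_i}|,A)+|g_{k_i}|^2/A,\qquad |h_{k_i}-h_{k_{i-1}}|\le C\sqrt\tau\sum_{k_{i-1}<k\le k_i}|\Delta_ku(t,X)|,$$

together with the boundedness of $H$. Apply Cauchy–Schwarz with the weight $w_k=\mu_t(B(X,r_k))/r_k$. This gives

$$\Big|\int_{\sigma>n}g\cdot h\,dP\Big|\le Ce(y)+\frac{CM}A+C(\Sigma_1\Sigma_2)^{1/2}+o(1),\tag{24}$$

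where

$$\Sigma_1=\sum_{k>k_*}\int\frac{|\Delta_ku(t,X)|^2}{w_k}\,dP,\qquad\Sigma_2=\tau\sum_{i=1}^M\ \sum_{k_{i-1}<k\le k_i}\int_{\sigma>k}\min(|g_{k_i}|,A)^2\,w_k\,dP.$$

Since $q_{k+1}(\omega)\subset B(X,r_k)$, we have $w_k\ge\mu_t(q_{k+1})/r_k$. By (15),

$$\Sigma_1\le\int_0^T\sum_{k>k_*}r_k\sum_{q\text{ of generation }k+1}\sup_q|\Delta_ku|^2\,dt\le C\|\nabla u\|^2_{L^2_{t,x}}\le C.$$

In $\Sigma_2$, the scales $k\le3k_*$ contribute, by (20), at most

$$CA^2\Theta\,\tau\sum_{k_*<k\le3k_*}\gamma(r_k)/r_k\le CA^2\Theta\,\tau(k_*+r_*^{-1})=o(1).$$

For $k>3k_*$ we have $w_k\le2\theta_k\le2\Theta$ on $\{\sigma>k\}$. For $k_{i-1}<k\le k_i$ we have $\|g_{k_i}-g_k\|_{L^2(P)}\le\|g_{k_i}-g_{k_{i-1}}\|_{L^2(P)}$. Therefore, by (14),

$$\Sigma_2\le4Z(y)+4\Theta\tau L\sum_{i=1}^M\|g_{k_i}-g_{k_{i-1}}\|^2_{L^2(P)}+o(1)\le4Z(y)+\frac{C\Theta}M+o(1).$$

**Conclusion.** The integral $\int g\cdot h\,dP$ does not depend on $y$. Add (22) and (24), average over $y$, and apply Lemmas 10 and 11:

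$$\limsup_{\tau\to0}\Big|\int g\cdot h\,dP\Big|\le C\Big(\delta+\frac1{\delta\sqrt\Lambda}+\sqrt{\frac\Theta M}+\frac MA\Big).$$

Here $\Theta$ depends only on $\delta$ and $\Lambda$. Let $A\to\infty$, then $M\to\infty$, then $\Lambda\to\infty$, and finally $\delta\to0$. This proves Proposition 7, and with it Proposition 6 and Theorem 1. $\square$
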